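\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Rvol}{Rvol}
\DeclareMathOperator{\ent}{ent}
\newcommand{\eps}{\varepsilon}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\SL}{\mathrm{SL}}

\begin{document}

\title[Length versus Volume]{Length versus volume\\ for random closed geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A filling closed geodesic on a closed hyperbolic surface lifts to a hyperbolic knot in the unit tangent bundle. We prove that for a random geodesic of length $\ell$ the complement has volume $(\pi/2+o(1))\ell$, whatever the surface. Earlier bounds placed this volume between about $\ell/\log\ell$ and a constant times $\ell$. The constant $\pi/2$ comes from the variational formula for renormalized volume and Nehari's bound.
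\end{abstract}

\maketitle

\section{Introduction}

Let $\Sigma$ be a closed oriented hyperbolic surface, and let $\gamma$ be an oriented primitive closed geodesic of length $\ell(\gamma)$. Its tangent vectors form a knot in the unit tangent bundle $T^1\Sigma$, whose complement we denote by $N_\gamma$. Its tangent lines form a knot in the projectivized tangent bundle, with complement $\overline N_\gamma$. Foulon and Hasselblatt \cite{FH} observed that such complements are hyperbolic when $\gamma$ fills $\Sigma$. Their volumes are then invariants of the free homotopy class of $\gamma$.

Bergeron, Pinsky and Silberman \cite{BPS} proved that the volume is at most $C\,\ell(\gamma)$, where $C$ depends on $\Sigma$. No reverse inequality holds for all $\gamma$, because the volume is constant on mapping class group orbits. The problem is to find its growth for a typical geodesic.

Computations on the modular surface by Brandts, Pinsky and Silberman \cite{BrPS} point to linear growth. Rodr\'iguez-Migueles \cite{RM} bounded the volume from below by the number of homotopy classes of arcs into which a pants decomposition cuts $\gamma$. Using this, Cremaschi, Krifka, Mart\'inez-Granado and Vargas Pallete \cite{CKMV} obtained a lower bound of order about $\ell/\log\ell$ for random geodesics, which to our knowledge is the best one available. That method cannot give a linear bound, since arcs of total length $\ell$ represent only $O(\ell/\log\ell)$ classes.

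Our main theorem gives the exact asymptotics.

\begin{theorem}\label{Thm:Main}
For every $\eps>0$, the proportion of oriented primitive closed geodesics of length at most $L$ which fill $\Sigma$ and satisfy
\begin{equation*}
\left|\frac{\vol N_\gamma}{\ell(\gamma)}-\frac{\pi}{2}\right|<\eps
\end{equation*}
tends to $1$ as $L\to\infty$. The same holds for $\overline N_\gamma$.
\end{theorem}

In particular, the growth rate depends on neither the genus nor the metric of $\Sigma$. Write $v_3=1.01494\dots$ for the volume of the regular ideal tetrahedron.

\begin{corollary}
For a proportion of geodesics tending to $1$, every ideal triangulation of $N_\gamma$ has more than $1.547\,\ell(\gamma)$ tetrahedra.
\end{corollary}

\begin{proof}
At least $\vol N_\gamma/v_3$ tetrahedra are needed, and $\pi/(2v_3)=1.5476\dots$.
\end{proof}

We do not treat surfaces with cusps, and we make no claim about the arithmetic links of \cite{BrPS}.

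The first part of the proof comes from the argument by which Kojima and McShane \cite{KM} bounded the volume of a mapping torus by its normalized entropy (see also \cite{BB}, and \cite{Rudd} for a better constant). They integrate the derivative of the renormalized volume along the Teichm\"uller axis and bound the integrand by Nehari's theorem. On a Teichm\"uller disc, the same bound makes the integrand the boundary value of a bounded holomorphic function, so Cauchy's formula gives its mean. This yields the rate $\pi/2$ for certain links of closed orbits in torus bundles. Averaging over circles in this way is familiar from the formula of Kontsevich and Forni for sums of Lyapunov exponents \cite{Forni}.

The second part shows that the volume per unit length of a link of closed orbits is the same whenever its strands are locally arranged as a Poisson process. We transplant pieces of the volume cocycle of one complement to another and prove that their sum has norm close to $v_3$. The pieces resemble the pockets of Minsky and Taylor \cite{MT}, and the estimate has precedents in Agol's lower bound for Haken manifolds \cite{AgolH} and in Behrstock's inequality \cite{Behrstock}.

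Section 2 collects background and computes the volume for torus bundles. Section 3 proves Theorem \ref{Thm:Main}. The appendix proves the Poisson law that we need for closed geodesics.

\section{Preliminaries}

The letter $C$ denotes positive constants depending at most on $\Sigma$.

\subsection{Flows and Rectangles}\label{Sub:Flows}

We consider two kinds of flows on a closed $3$-manifold $M$. One is the geodesic flow on $T^1\Sigma$. The other is the suspension flow of a matrix in $\SL_2(\mathbb Z)$ of trace greater than $2$, with return time equal to the logarithm of the larger eigenvalue.

The orbit space $\cO$ of the flow on the universal cover $\widetilde M$ is a diagonal strip in $\mathbb R^2$ in the first case, and $\mathbb R^2$ in the second. The stable and unstable foliations are vertical and horizontal. A \emph{rectangle} is a compact subset $I\times J\subset\cO$, where $I,J$ are intervals.

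A point $g\in\widetilde M$ determines \emph{standard coordinates} $(x,y)$ on every rectangle containing its orbit. For a suspension these are the eigencoordinates on the flat fiber of area one through $g$. For the geodesic flow, place $g$ at $i$ in the upper half plane, pointing upwards, and give the geodesic from $y$ to $1/x$ the coordinates $(x,y)$. Flowing $g$ for time $t$ replaces $(x,y)$ by $(e^tx,e^{-t}y)$. Near the origin, the coordinates of nearby points differ by maps which are $C^1$-close to translations. We give $M$ the invariant measure $dx\,dy\,dt$, of total mass $|M|$.

Let $K$ be a nonempty finite union of closed orbits, of total period $\ell(K)$, and put $N=M-K$. The lifts of $K$ form a closed discrete set $P\subset\cO$, no two points of which lie on one leaf. A rectangle is \emph{empty} if its interior misses $P$. An empty rectangle is \emph{maximal} if each side has a point of $P$ in its interior; these four points are its \emph{vertices}. On the orbit corresponding to a vertex there is exactly one point in whose coordinates the rectangle is a square. We call it a \emph{corner}.

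When $M=T^1\Sigma$ we always assume that $K$ is $\delta$-dense for a small $\delta$. Empty squares containing the origin then have side $O(\delta)$. In particular the flow has no perfect fits relative to $K$, a condition which is automatic for suspensions.

Let $\cL$ be the universal cover of $\cO-P$, completed by adding its branch points over $P$. We call these points \emph{cusps}. They correspond equivariantly to the cusps of $\widetilde N$.

\begin{theorem}[Agol and Gu\'eritaud; see \cite{AgolV,Gueritaud,LMT,Tsang}]
The manifold $N$ has an ideal triangulation whose tetrahedra in $\widetilde N$ correspond to the lifts to $\cL$ of maximal rectangles, with the same vertices. The order top, bottom, left, right orients them coherently.
\end{theorem}

This triangulation is veering, so $N$ is hyperbolic \cite{HRST}.

\subsection{Volume and Cocycles}

We use four standard facts about a cusped hyperbolic $3$-manifold $N$ of finite volume; see \cite{Thurston}.

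\begin{enumerate}
\item[(V1)] The straightened tetrahedra of an ideal triangulation cover almost every point with total degree one.
\item[(V2)] If $c$ is a bounded invariant alternating cocycle on quadruples of cusps of $\widetilde N$, then its value on an ideal triangulation is at most $\|c\|_\infty\vol N/v_3$.
\item[(V3)] If $N$ fibers with fiber $F$, then the geodesic representatives of disjoint essential ideal arcs in $F$ have an $r$-neighborhood of volume at most $C_r|\chi(F)|$, where $C_r$ depends only on $r$.
\item[(V4)] The part of an ideal tetrahedron at distance more than $r$ from a given edge has volume at most $\eta(r)$, where $\eta(r)\to0$ as $r\to\infty$.
\end{enumerate}

For (V2), send the vertices of a relative fundamental cycle equivariantly to cusps, and use that the simplicial volume is $\vol N/v_3$. For (V3), realize the arcs on a pleated surface and take a maximal $1$-separated set in it. If a point of this set has injectivity radius $s$, then the ball of radius $r+1$ about its image has volume $O_r(\min(s,1))$, while its own ball of radius $1/2$ has area at least a constant times $\min(s,1)$. Fact (V4) follows from Dini's theorem on the sphere of cross-ratios.

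The next lemma is a local form of the linear upper bounds in \cite{BPS,KM}.

\begin{lemma}\label{Lem:Local}
If the corners of a set of tetrahedra lie in $j$ arcs of $K$ of length at most $1$, then the union of the straightened tetrahedra has volume at most $Cj$. The same holds in a finite cover of $N$, if arcs are counted with their branching indices.
\end{lemma}

\begin{proof}
Call two maximal rectangles \emph{near} if, in the coordinates at any corner of either one, their Hausdorff distance is at most a tenth of its side. Both sides of the inequality are multiplicative under covers. By residual finiteness of $\pi_1M$, we may therefore assume that no maximal rectangle is near a nontrivial translate of itself.

Choose a maximal invariant family of pairwise non-near maximal rectangles, and attach every maximal rectangle equivariantly to a near member of the family. This divides the tetrahedra into clusters. The rectangles of a cluster share an interior point. If we lift them through one lift of that point, each vertex lifts to a single cusp. The convex hull of $s$ ideal points has volume at most $2sv_3$. Hence any set of tetrahedra in a cluster which has $s$ distinct vertices covers volume at most $2sv_3$.

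It remains to see that a unit arc of an orbit $z\in P$ contains corners from boundedly many clusters. In the coordinates at its midpoint, the rectangles concerned have bounded aspect ratio. Suppose that $\Delta$ and $\Delta'$ both have $z$ as bottom vertex. Then $\Delta$ contains a square of comparable size based at $z$ in one of the two upper quadrants. The rectangle $\Delta'$ has a vertex in each of these quadrants, and $\Delta$ is empty, so $\Delta'$ is not much smaller than $\Delta$. Thus all rectangles with $z$ on a given side have comparable sizes. By compactness they are near boundedly many members of the family. Clusters lift to every cover of $N$, which gives the last assertion.
\end{proof}

\subsection{Renormalized Volume}

Let $X,Y$ be marked closed Riemann surfaces of the same genus, at least two. Denote by $\Rvol(X,Y)$ the renormalized volume of the quasi-Fuchsian manifold which they bound, and by $q(X,Y)$ the Schwarzian of its projective structure on $X$. We choose the sign of $q$ so that the variational formula of Krasnov and Schlenker \cite{KS,Schlenker}, for a Beltrami differential $\mu$ on $X$, reads
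\begin{equation}\label{Eq:Var}
d\Rvol(\mu)=\operatorname{Re}\int_X q(X,Y)\,\mu .
\end{equation}
Nehari's theorem gives
\begin{equation}\label{Eq:Nehari}
\int_X|q(X,Y)|\le 3\pi|\chi(X)| .
\end{equation}

The map $Y\mapsto q(X,Y)$ is the Bers embedding, and is antiholomorphic. Let $X_w$ be the deformation of $X$ by $w\nu$. Let $\|\nu\|$ be the $L^2$ norm of the harmonic representative of $\nu$, in curvature $-1$; this is our normalization of the Weil--Petersson metric. The Ahlfors--Weill formula \cite{GL} gives
\begin{equation}\label{Eq:AW}
\int_X q(X,X_w)\,\nu=-\tfrac12\,\overline w\,\|\nu\|^2+O(|w|^2).
\end{equation}
The sign is forced by $\Rvol\ge0$ \cite{BBB}.

Finally, let $\varphi$ be a pseudo-Anosov map with mapping torus $N_\varphi$ and unit speed Teichm\"uller axis $X(t)$. The renormalized volume differs from the volume of the convex core by a bounded amount \cite{Schlenker}. The estimate for convex cores in \cite[Appendix]{KM} therefore gives
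\begin{equation}\label{Eq:KM}
\lim_{t\to\infty}\frac{\Rvol(X(t),X(0))}{t}=\frac{\vol N_\varphi}{\ent\varphi}.
\end{equation}

\subsection{Volume versus Length in Torus Bundles}

Let $Z$ be a set of $n\ge1$ points in $m^{-1}\mathbb Z^2/\mathbb Z^2$, where $m\ge3$. The quotient $\SL_2(\mathbb R)/\Gamma(m)$ by the principal congruence subgroup parametrizes flat tori marked by $Z$. A closed orbit of the flow $\operatorname{diag}(e^t,e^{-t})$ of period $t_0$ determines a suspension $M$, in which $Z$ sweeps out a link $K$ with $\ell(K)=nt_0$.

\begin{proposition}\label{Prop:Torus}
For every $\alpha>0$ there is a sequence of closed orbits, equidistributing in $\SL_2(\mathbb R)/\Gamma(m)$, for which
\begin{equation*}
\left|\frac{\vol(M-K)}{\ell(K)}-\frac\pi2\right|<\alpha .
\end{equation*}
\end{proposition}

\begin{proof}
Take $k\ge7$ and a cover of the torus, of some degree $d$, branched with index $k$ at every point over $Z$ and nowhere else. A subgroup $\Gamma'$ of finite index in $\Gamma(m)$ lifts to affine maps of this cover. We obtain a Teichm\"uller curve $V$ uniformized by $\Gamma'$. There are closed orbits equidistributing in $\SL_2(\mathbb R)/\Gamma'$ \cite{CS}. We first compute the volumes of their closed mapping tori $N_\varphi$.

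Fix $X\in V$, and write its Teichm\"uller disc as $\{X_w:|w|<1\}$, with $|\nu|=1$. Define $h$ by $\overline{h(w)}=\int_Xq(X,X_w)\nu$. It is holomorphic, and it is bounded by (\ref{Eq:Nehari}).

The function $h$ extends continuously, jointly with $X$, to each boundary point $\zeta$ which represents an irrational direction. Indeed, as $w\to\zeta$, the direction of a shortest curve of the torus tends to that of $\zeta$. In that direction $X_w$ has a cylinder of modulus bounded below. Its core curves have bounded length in the quasi-Fuchsian manifold, and they accumulate on the minimal filling lamination of direction $\zeta$. By continuity of length \cite{Brock}, every limit manifold has this ending lamination. By \cite{BCM} the limit is unique.

For the unit tangent vector $e^{i\theta}\nu$ at $X$, with irrational backward endpoint, put
\begin{equation*}
f(X,\theta)=\operatorname{Re}\bigl(e^{-i\theta}h(-e^{i\theta})\bigr).
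\end{equation*}
By (\ref{Eq:Var}) and (\ref{Eq:KM}), the mean of $f$ on a closed geodesic is $\vol N_\varphi/\ent\varphi$. The function $f$ is bounded and continuous on a set of full measure which contains all closed geodesics. So these means converge to the mean of $f$ on the unit tangent bundle of $V$. Cauchy's formula and (\ref{Eq:AW}) give
\begin{equation*}
\frac1{2\pi}\int_0^{2\pi}f(X,\theta)\,d\theta=-\operatorname{Re}h'(0)=\tfrac12\|\nu\|^2 .
\end{equation*}
The limit is thus half the ratio of the Weil--Petersson area of $V$ to its Teichm\"uller area.

The Teichm\"uller area is $\pi|\chi(V)|/2$. The Weil--Petersson area form is half of $\sum d\ell\wedge d\tau$, and its integral is $\pi^2$ times the degree of the Mumford class $\kappa_1$ on the completed curve \cite{Wolpert}. For a Teichm\"uller curve of abelian differentials with zeros of orders $m_i$, this degree is
\begin{equation*}
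\frac{|\chi(V)|}{2}\sum_i\frac{m_i(m_i+2)}{m_i+1};
\end{equation*}
see \cite[\S4]{CM}. Here there are $nd/k$ zeros of order $k-1$. Hence
\begin{equation*}
\frac{\vol N_\varphi}{\ent\varphi}\longrightarrow\frac\pi2\,nd\,(1-k^{-2}).
\end{equation*}

The cusp neighborhoods of $M-K$ whose shortest slopes have length one are embedded and disjoint, by Shimizu's lemma. So $N_\varphi$ is a Dehn filling of a $d$-fold cover of $M-K$ along slopes of length at least $k$. By \cite[Theorem 1.1]{FKP},
\begin{equation*}
\bigl(1-(2\pi/k)^2\bigr)^{3/2}\le\frac{\vol N_\varphi}{d\,\vol(M-K)}\le1 .
\end{equation*}
Since $\ell(K)=n\ent\varphi$, it suffices to take $k$ large.
\end{proof}

\section{Proof}

\subsection{Projections}

A \emph{box} is a rectangle $R=I\times J$ which contains at least two points of $P$ and whose sides lie on leaves missing $P$. For intersecting boxes, write $R\prec R'$ if at most one point of $P\cap R$ lies over $I'$. A family of boxes is \emph{admissible} if any two distinct members are disjoint or are related by $\prec$ in some order. Fix an admissible family.

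A \emph{sheet} is a component $A\subset\cL$ of the preimage of a box $R_A$. We use $\prec$ also for sheets. The vertical rays from a cusp are its \emph{prongs}; they point alternately up and down. Their union is the \emph{leaf} of the cusp. The components of its complement are \emph{sectors}, and each contains one horizontal ray from the cusp. Two observations will be used repeatedly.
\begin{enumerate}
\item[(L1)] A connected set which misses a cusp and all its upward prongs lies in one downward prong together with the two adjacent sectors. The same holds with up and down exchanged.
\item[(L2)] If a sheet $A$ meets the leaf of a cusp $c\notin A$, then $R_A$ lies entirely above or entirely below $c$.
\end{enumerate}

The leaves of the cusps of $A$ cut $\cL$ into regions, which we call the \emph{gaps} of $A$. Each meets $A$ in one vertical strip. The cusps and gaps of $A$ are the vertices of a bipartite tree, in which gaps have valence at most two. Let $p_A$ send a point of $\cL$ to the gap containing it, or to the cusp of $A$ on whose leaf it lies.

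We single out two kinds of sets of vertices. A \emph{side} of $A$ is the $p_A$-image of a lift to $A$ of the top or bottom of $R_A$. A connected set lying above $R_A$ crosses only upward prongs of cusps of $A$, so it projects into a side; the same holds below $R_A$. The \emph{star} of a cusp $c\in A$ consists of $c$, the adjacent gaps, and the gaps through which the horizontal rays from $c$ leave $A$.

\begin{lemma}\label{Lem:Star}
Suppose that $A\prec B$ share a cusp $c$. For every cusp $v$, either $p_A(v)$ lies in the star of $c$ in $A$, or $p_B(v)$ lies in the star of $c$ in $B$.
\end{lemma}

\begin{proof}
If $p_A(v)$ is neither $c$ nor an adjacent gap, then $v$ lies on or beyond the leaf of a cusp $c'\in A$ at distance two from $c$ in the tree. A horizontal ray from $c$ meets this leaf. Since $c'$ does not lie over the horizontal interval of $R_B$, the ray first leaves $B$. The vertical line through the exit point separates $v$ from the interior of $B$. So $p_B(v)$ is the gap containing the exit point.
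\end{proof}

We say that $A$ \emph{sees} a quadruple $\sigma$ of cusps if $p_A$ is injective on $\sigma$.

\begin{lemma}\label{Lem:Few}
Fix $\sigma$, and consider the sheets $A$ which see it.
\begin{enumerate}
\item With at most one exception, two points of $p_A(\sigma)$ lie in a common star or side.
\item With at most $C$ exceptions, $p_A(\sigma)$ lies in a star. Here $C$ is absolute.
\end{enumerate}
\end{lemma}

\begin{proof}
Call a cusp \emph{central} if each of its sectors contains at most two points of $\sigma$. Every sheet $A$ which sees $\sigma$ contains a central cusp. To find one, take a vertex of its tree whose complementary components each contain at most two points of $p_A(\sigma)$. If this vertex is a gap, move one step into a component containing exactly two.

Moreover, $A$ meets the leaf of every central cusp. Otherwise $A$ would lie in one sector, and $p_A$ would be constant outside that sector, where there are at least two points of $\sigma$.

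(1) Let $A\ne B$ both see $\sigma$. By (L2) they lie over different boxes. Name them so that $R_A\cap R_B=\emptyset$ or $A\prec B$, and let $c\in A$ be central. It suffices to find a star or side $U$ of $A$, and a star or side $U'$ of $B$, such that every cusp $v$ has $p_A(v)\in U$ or $p_B(v)\in U'$. If $c\in B$, this is Lemma \ref{Lem:Star}.

Suppose that $c\notin B$. By (L2) we may assume that $R_B$ lies above $c$. A segment $\alpha$ of an upward prong joins $c$ to a lift $\beta\subset B$ of the bottom of $R_B$. Put $U'=p_B(\beta)$. If the boxes are disjoint, then $\beta$ lies above $R_A$, and $p_A(\beta)$ lies in a side $U$. If $A\prec B$, then $p_A(\beta)$ lies in the star $U$ of $c$.

Let $p_B(v)\notin U'$. Then some cusp $e\in B$ has a downward prong meeting $\beta$, and $v$ lies in a sector of $e$ not adjacent to this prong. The cusp $e$ is higher than $c$ and does not project into $R_A$. Hence the connected set $A\cup\alpha\cup\beta$ misses $e$ and its upward prongs. By (L1), the leaves of all cusps of $A$ lie in the two sectors adjacent to the prong. Therefore $p_A(v)=p_A(e)\in p_A(\beta)\subset U$.

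(2) We first show that, among $13$ sheets which see $\sigma$, two share a central cusp. Suppose not, and choose a central cusp in each. At most four of these belong to $\sigma$. At most four have three points of $\sigma$ in distinct sectors, since a triple determines such a cusp. Each of the others divides $\sigma$ into two pairs. Their leaves are disjoint, so the division is always the same and the leaves are linearly ordered.

Take five of them, $c_1,\dots,c_5$ in order, with $c_i\in A_i$. Let $i\in\{2,3,4\}$ and $j\ne i$. The sheet $A_j$ meets the leaves of $c_1$ and $c_5$. By (L1) and (L2), the two sectors of $c_i$ containing those leaves are adjacent, and $A_j$ crosses the prong between them. Two of these three prongs point the same way, say those of $c_i$ and $c_j$ point down. Then $c_j$ is below $c_i$ and $c_i$ is below $c_j$, which is absurd.

Now suppose that there are sufficiently many exceptions to (2). Ramsey's theorem gives six exceptions $A_1,\dots,A_6$ which pairwise share central cusps and satisfy $A_i\prec A_j$ for $i<j$. For $i\le5$, the sheet $A_6$ meets the leaf of only one cusp of $A_i$, because it cannot reach the leaves of the neighboring cusps. So $A_i$ has only one central cusp, and $A_1,\dots,A_5$ all contain the same central cusp $c$. By Lemma \ref{Lem:Star}, each point of $\sigma$ projects outside the star of $c$ in at most one of these five sheets. Hence one of them is not an exception, a contradiction.
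\end{proof}

Let $z_1,\dots,z_s$ be the points of $P$ in a box, from left to right. Its \emph{outer arcs} form five systems:
\begin{itemize}
\item the segments from $z_i$ to $z_{i+1}$;
\item the arcs from $z_1$ to $z_i$ passing above all intermediate points;
\item the arcs from $z_1$ to $z_i$ passing below all intermediate points;
\item the arcs going horizontally from $z_i$ and then vertically to $z_1$;
\item the arcs going horizontally from $z_i$ and then vertically to $z_s$.
\end{itemize}
The arcs of each system can be made disjoint by an isotopy. Two cusps of a sheet are \emph{close} if they are joined by a path of at most two lifted outer arcs in that sheet.

Define $\bar p_A$ by composing $p_A$ with the map which sends a gap to the adjacent cusp on its left, or on its right if there is none on its left. Under this map the members of a star or side become pairwise close.

\begin{lemma}\label{Lem:Outside}
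Let $\Delta$ be a lifted maximal rectangle, with vertex set $\sigma$. If $A$ sees $\sigma$ but does not contain $\Delta$, then the points of $\bar p_A(\sigma)$ are pairwise close.
\end{lemma}

\begin{proof}
If $\Delta$ extends above or below $R_A$, take a horizontal segment $\beta$ across $\Delta$ at such a height. Then $p_A(\sigma)\subset p_A(\beta)$ lies in a side.

Otherwise $\Delta$ meets $A$, because it meets the leaf of a cusp of $A$. A vertex outside $A$ projects to a gap through which $\Delta$ leaves $A$, on the left or on the right. Since $A$ sees $\sigma$, the top and bottom vertices lie in $A$. Every vertex in $A$ is joined to each of these gaps by a horizontal segment in $\Delta$, and the claim follows.
\end{proof}

\subsection{Towers}

We now construct admissible families containing most of the tetrahedra. Fix a small $\eps>0$. Choose $r$ large with $\eta(r-1)<\eps$, and $\rho$ with $e^{-\rho^2}<\eps$. Let $m_0$ be large in terms of $\eps$ and $\rho$, with $C_r/m_0<\eps$.

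For every sufficiently large integer $S$ there are intervals $[a,b]\subset[0,S]$ with integer endpoints, called \emph{levels}, such that:
\begin{itemize}
\item each length $m=b-a$ satisfies $m\ge m_0$ and $a+3m\le S-2$;
\item the distance between two levels is at least twice the smaller length;
\item the lengths add up to at least $(1-\eps)S$.
\end{itemize}
To construct them, choose $S\gg m_1\gg\dots\gg m_k\ge m_0$ with $(2/3)^k<\eps/2$. Place intervals of length $m_1$ at mutual distance $2m_1$, fill the remaining spaces in the same way with intervals of length $m_2$, and so on. Each step uses about a third of what is left. Put $T=S\log2$ and $D=2^S$.

A \emph{pattern} is a finite subset of $[0,D]^2$. A level $[a,b]$ of length $m$ divides this square into \emph{cells} of width $2^{-a}$ and height $2^b$. We \emph{retain} a cell if the pattern has at most $2D^2$ points, the cell contains at least two of them, and any two in the cell differ by more than $2^{-a-3m}$ in $x$ and by more than $2^{b-3m}$ in $y$. For a Poisson pattern of intensity one, a given cell is retained with probability $1-O(2^{-m})$.

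For a point $z$ of the pattern and $t\in[0,T]$, let $W$ be the rectangle centered at $z$ with half-sides $\rho e^{-t}$ and $\rho e^t$. Call $(z,t)$ \emph{good} if each open quadrant of $W$ contains a point of the pattern, and the concentric rectangle $20W$ lies in a retained cell. For a Poisson pattern the first condition fails with probability at most $4\eps$. The second holds with probability near one when $t/\log2$ lies in a level, at distance at least $\sqrt{m_0}$ from its ends. Thus
\begin{equation}\label{Eq:Good}
\mathbb E\sum_z\bigl|\{t:(z,t)\text{ is good}\}\bigr|\ge(1-C\eps)D^2T .
\end{equation}

Consider a sequence of pairs $(M,K)$ as in \S\ref{Sub:Flows} whose densities $\lambda=\ell(K)/|M|$ tend to infinity. A \emph{block} is a flow box $Q\times[0,T]$ with embedded interior. Its base $Q$ is a transverse rectangle identified with $[0,D]^2$, respecting the two foliations. We require this identification to agree, up to translation and distortion $1+o(1)$, with $\sqrt\lambda$ times the standard coordinates at a point of $Q$. The block has the pattern $K\cap Q$.

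A \emph{Poisson tower} is a choice, for each member of the sequence, of blocks with disjoint interiors such that:
\begin{itemize}
\item their number is $(1+O(\eps))\,\ell(K)/(D^2T)$;
\item the empirical distribution of their patterns converges weakly to the Poisson law of intensity one.
\end{itemize}
The tower is \emph{layered} if $M-K$ fibers, with fiber $F$ transverse to the flow, and the bases lie in $j$ fibers with $j\,|\chi(F)|\le C\ell(K)/S$. For layered towers we also allow $M$ to be replaced by a finite cover branched along components of $K$ which miss the blocks. Lengths are then counted with branching indices.

Shrink each retained cell slightly, without losing any point of the pattern, so that it becomes a box. The lifts of these boxes to $\cO$ form an admissible family, for the following reasons. Boxes of the same level in one block are disjoint. Cells of different levels in one block meet in a full strip of each. By the spacing of the levels, this strip has relative width at most $2^{-3m}$ in the cell whose level has the smaller length $m$, so it contains at most one point. Finally, an orbit meeting boxes of two different lifted blocks crosses their bases at times at least $T$ apart. The later box then overlaps the earlier base in width at most $2^{1-S}<2^{-a-3m}$.

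The same estimates show, also in the branched case, that two distinct sheets share at most one cusp. So a tetrahedron lies in at most one box.

\begin{proposition}\label{Prop:Compare}
Suppose that a sequence $N=M-K$ as in \S\ref{Sub:Flows} has a Poisson tower, and that a sequence $N'=M'-K'$ has a layered Poisson tower. Then
\begin{equation*}
\liminf\frac{\vol N}{\ell(K)}\ \ge\ (1-C\eps)\limsup\frac{\vol N'}{\ell(K')}-C\eps .
\end{equation*}
\end{proposition}

\begin{proof}
Pass to subsequences realizing the two limits. We begin in $N'$. Let $E$ be the $r$-neighborhood of the geodesic representatives of all outer arcs. For one fiber, one level and one of the five systems, these arcs are disjoint. There are at most $S/m_0$ levels, so (V3) gives
\begin{equation*}
\vol E\le C\,C_r\,\ell(K')/m_0\le C\eps\,\ell(K').
\end{equation*}
For a box $R'$, let $d_{R'}:N'\to\mathbb Z$ be the sum of the local degrees of the straightened tetrahedra contained in $R'$. Put $U_{R'}=\{d_{R'}\ne0\}-E$.

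A good pair $(z,t)$ in a block is a point of $K'$. A maximal rectangle with a corner within time one of this point has aspect ratio less than $8$ at time $t$. It contains no quadrant of $W$, so it lies in $20W$, and hence in a box. By (\ref{Eq:Good}) and Fatou's lemma, the good points eventually have length at least $(1-C\eps)\ell(K')$. Therefore the corners of the tetrahedra lying in no box are covered by $C\eps\,\ell(K')$ arcs of length at most one. Lemma \ref{Lem:Local} and (V1) now give
\begin{equation}\label{Eq:Model}
\sum_{R'}\vol U_{R'}\ge\vol N'-C\eps\,\ell(K').
\end{equation}

The \emph{type} of a box is the permutation relating the horizontal and vertical orders of its points. Let $w(\omega)$ be the largest value of $\vol U_{R'}$ among boxes of type $\omega$, or zero if there is none. There are finitely many types, and $w(\omega)\le v_3(2D^2)^4$. The list of retained cells and their types is locally constant at almost every Poisson pattern. Since both towers are Poisson,
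\begin{equation}\label{Eq:Match}
\frac1{\ell(K)}\sum_R w(\text{type of }R)\ \ge\ \frac{1-C\eps}{\ell(K')}\sum_{R'}\vol U_{R'}-o(1),
\end{equation}
where $R$ runs over the boxes of $N$.

For each $R$ whose type has $w>0$, choose $R'$ attaining this value, and choose a sheet $A$ over $R$. A homeomorphism $R\to R'$ respecting the foliations and the marked points induces a map $\iota$ from the cusps of $A$ to $\partial\widetilde{N'}=\partial\mathbb H^3$. It is equivariant under the stabilizer $\pi_1(R-P)$ of $A$. Let $\psi$ be the lift to $\mathbb H^3$ of the function equal to $\operatorname{sign}d_{R'}$ on $U_{R'}$ and to zero elsewhere. Define
\begin{equation*}
c_A(\sigma)=\int_{[\iota\bar p_A(\sigma)]}\psi\,d\!\vol ,
\end{equation*}
where the brackets denote the oriented ideal tetrahedron. This is an alternating cocycle on the cusps of $\widetilde N$, invariant under the stabilizer of $A$. Define $c_A$ for the other sheets by equivariance, and put $c=\sum_Ac_A$.

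We have $|c_A|\le v_3$, and $c_A(\sigma)=0$ unless $A$ sees $\sigma$. If two distinct points of $\bar p_A(\sigma)$ are close, then the corresponding edge lies within distance one of the lifted outer arcs. So $|c_A(\sigma)|\le\eta(r-1)<\eps$ by (V4). If all four are pairwise close, then the tetrahedron lies in the lift of $E$, since $r$ is large, and $c_A(\sigma)=0$. By Lemma \ref{Lem:Few}, the sum defining $c$ is finite and
\begin{equation*}
\|c\|_\infty\le v_3+C\eps .
\end{equation*}

Evaluate $c$ on the triangulation of $N$. The result is the sum, over one sheet $A$ for each box $R$, of the values of $c_A$ on all tetrahedra of $\widetilde N$ modulo the stabilizer of $A$. By Lemma \ref{Lem:Outside}, only tetrahedra contained in $A$ contribute. These are determined by the type of $R$, and $\iota$ carries them to the tetrahedra contained in $R'$. Their contribution is $\int_{U_{R'}}|d_{R'}|\ge\vol U_{R'}$. Thus (V2) gives
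\begin{equation*}
(1+C\eps)\vol N\ge\sum_Rw(\text{type of }R).
\end{equation*}
Combine this with (\ref{Eq:Model}) and (\ref{Eq:Match}).
\end{proof}

\subsection{Construction of Towers}

\begin{lemma}\label{Lem:TorusTower}
There is a sequence of links of closed orbits in suspensions which has a layered Poisson tower and satisfies $\vol(M-K)/\ell(K)\to\pi/2$.
\end{lemma}

\begin{proof}
Let $m=n^3$, and let $Z$ consist of $n$ independent uniform points of $m^{-1}\mathbb Z^2/\mathbb Z^2$. They are distinct with probability $1-o(1)$. A fixed flat torus of area one can be packed, up to area $o(1)$, with horizontal squares of side $D/\sqrt n$. The patterns in any two squares are asymptotically independent and Poisson. So their empirical distribution converges in probability to the Poisson law.

By Fubini's theorem we can choose $Z$, for each $n$, so that the marked tori in an open subset of $\SL_2(\mathbb R)/\Gamma(m)$ of measure $1-o(1)$ have such packings, with errors uniformly $o(1)$. Proposition \ref{Prop:Torus} gives a long closed orbit which spends a fraction $1-o(1)$ of its time in this set and has volume ratio $\pi/2+o(1)$. Choose fibers at spacing $T$. For a suitable starting time, all but a fraction $o(1)$ of them lie in the open set. Use their squares as bases. Since $|\chi(F)|=n$, the tower is layered.
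\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{Thm:Main}}]
Let $M=T^1\Sigma$, and let $K$ be either the orbit $\gamma$ or its union with the reversed orbit. In the second case $M-K$ double covers $\overline N_\gamma$ and $\ell(K)=2\ell(\gamma)$. In both cases, therefore, we must show that $\vol(M-K)/\ell(K)\to\pi/2$ in probability.

Fix a Birkhoff section $F$ of the geodesic flow \cite{Fried}, with boundary link $K_0$. Its interior is a fiber of $M-K_0$, and its return time is bounded above and away from zero. Let $\tau$ be the mean return time. Given $\eps$, we choose two compact transverse surfaces, each of which sweeps out in time $T$ an embedded region of relative measure $1-O(\eps)$.

For the first, take a small transverse disc with all return times at least $T/\eps$. By ergodicity its forward orbits cover almost all of $M$. Cut the orbit segments between returns into pieces of length $T$, and take a large compact part of the surface formed by the initial points.

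The second lies in the $j$-fold cyclic cover of $M-K_0$ dual to $F$, where $j=\lceil(1+\eps)T/\tau\rceil$. If $S$ is large, the ergodic theorem shows that the $j$-th return time exceeds $T$ on all but a fraction $\eps$ of $F$. Take a large compact part of that open set, in one lift of $F$.

As $L\to\infty$, each surface can be covered up to area $o(1)$ by disjoint bases of blocks, by placing grids in small foliated patches. By Lemma \ref{Lem:Poisson} below, there are sets of geodesics of proportion tending to one such that, along every sequence chosen from them, $K$ is $o(1)$-dense and both families of blocks are Poisson towers. Sufficiently dense geodesics fill $\Sigma$.

Apply Proposition \ref{Prop:Compare} to the first tower and the layered tower of Lemma \ref{Lem:TorusTower}. It gives
\begin{equation*}
\liminf\frac{\vol(M-K)}{\ell(K)}\ge\frac\pi2-C\eps .
\end{equation*}

The second tower lies in the $j$-fold cyclic cover of $M-(K\cup K_0)$. There the link has length $(1+o(1))j\,\ell(K)$, and the fiber has $|\chi|\le C\ell(K)$. Since $j\ge S/C$, this tower is layered. Apply Proposition \ref{Prop:Compare} again, now with the torus bundles in the role of $N$. Volume decreases under Dehn filling, so
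\begin{equation*}
\limsup\frac{\vol(M-K)}{\ell(K)}\le\limsup\frac{\vol\bigl(M-(K\cup K_0)\bigr)}{\ell(K)}\le\frac\pi2+C\eps .
\end{equation*}
As $\eps$ is arbitrary, the theorem follows.
\end{proof}

\section{Appendix}

Poisson laws for visits to small sets are well known in hyperbolic dynamics; see \cite{Dolgopyat}. We prove the version used above.

\begin{lemma}\label{Lem:Poisson}
Fix a compact transverse surface in $M=T^1\Sigma$. Let $\lambda=L/|M|$ if $K=\gamma$, and $\lambda=2L/|M|$ if $K$ includes the reversed orbit. For each $L$, fix disjoint bases of scale $D/\sqrt\lambda$ in this surface, with total area bounded below.

Choose $\gamma$ uniformly among the oriented primitive closed geodesics of length at most $L$. Then, in probability, $\ell(\gamma)/L\to1$, the orbit $\gamma$ is $o(1)$-dense, and the empirical distribution of the patterns of $K$ converges to the Poisson law of intensity one.
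\end{lemma}

\begin{proof}
We first replace $\gamma$ by a segment $\{g_tv:0\le t\le L\}$, where $v$ is uniformly distributed in $M$. Visits of the reversed segment to $Q$ are visits of the segment to $-Q$.

Fix a small $u_0>0$. For $j\ge0$, the set of $v$ such that $g_uv$ is within $\delta$ of $\pm v$ for some $u\in[j,j+1]$, $u\ge u_0$, has measure $O(\delta)$, uniformly in $j$. Indeed, lift $v$ to a fundamental domain, and let $v^\pm$ be its endpoints. There are $O(e^j)$ possible deck transformations $h\ne1$. For each, $h^{-1}v^+$ must lie within $O(\delta)$ of $v^+$ or $v^-$. When $j$ is large, $h^{-1}$ expands the relevant interval by a factor comparable to $e^j$. For fixed $v^-$, this confines $v^+$ to a set of length $O(\delta e^{-j})$. For bounded $j$ the same holds because each $h$ is hyperbolic.

Call two visits \emph{consecutive} if their times differ by less than $(\log L)^2$. There are on the order of $L$ bases, of diameter $O(L^{-1/2})$. By the preceding estimate, the expected number of consecutive visits to $Q\cup-Q$, summed over $Q$, is $O(L^{1/2}\log^2L)$. The total number of consecutive pairs of visits to all bases and their reverses is $O(L\log^2L)$. Hence, for all but a fraction $o(1)$ of pairs $(Q,Q')$, the probability of consecutive visits to $\pm Q\cup\pm Q'$ is at most $L^{-1/4}$.

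Fix such a pair, and subrectangles $E_1,\dots,E_k$ of $Q\sqcup Q'$. Approximate the indicator functions of short flow boxes on $\pm E_i$ from above and below by functions smoothed at scale $L^{-2}$. Exponential mixing of order $k$ \cite[Theorem 1.1]{BEG} bounds the error in a $k$-fold correlation by a product of Sobolev norms times a factor decaying exponentially in the smallest time gap. At gaps of at least $(\log L)^2$, this is smaller than every power of $L^{-1}$. So the expected number of $k$-tuples of pairwise nonconsecutive visits to $E_1,\dots,E_k$ tends to the product of their areas in block coordinates.

It follows that each moment of the total number of visits is bounded by a power of $\log L$. By Cauchy--Schwarz, tuples containing consecutive visits contribute $o(1)$. Thus all factorial moments converge, and the patterns in $Q$ and $Q'$ are asymptotically independent and Poisson. Chebyshev's inequality gives convergence of the empirical distribution. The segment is $o(1)$-dense by ergodicity.

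We now pass to closed geodesics. By the prime geodesic theorem there are about $e^L/L$ of length at most $L$, and all but a fraction $O(e^{-b})$ have length in $[L-b,L]$. Fix $b$ and a small $\delta>0$. On each of these orbits mark about $L$ points at unit spacing. For each marked point, consider the vectors whose orbits stay within $\delta$ of its orbit for time $L$. This set has measure at least a constant times $e^{-L}$.

These sets have bounded overlap, for fixed $b$ and $\delta$. Indeed, if two of them meet and the periods differ by at most $\delta$, then the closed orbits are freely homotopic, hence equal, and the marked points are close along the orbit.

A segment from one of these sets stays within $L^{-2}$ of the closed orbit except during time $O(\log L)$. The patterns of the two therefore differ by displacements $o(1)$, by $O(\log L)$ points in all, and by crossings within $O(L^{-2})$ of the boundaries of the bases. For a uniform segment, the number of such crossings is $o(L)$ in probability. So the proportion of closed geodesics which violate the conclusion by a fixed amount is at most a constant times a probability which tends to zero, plus $O(e^{-b})$. Let $b\to\infty$.
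\end{proof}

\begin{thebibliography}{99}

\bibitem{AgolH} I.~Agol, Lower bounds on volumes of hyperbolic Haken 3-manifolds, preprint (1999).

\bibitem{AgolV} I.~Agol, Ideal triangulations of pseudo-Anosov mapping tori, Contemp. Math., 560 (2011), 1--17.

\bibitem{Behrstock} J.~Behrstock, Asymptotic geometry of the mapping class group and Teichm\"uller space, Geom. Topol., 10 (2006).

\bibitem{BPS} M.~Bergeron, T.~Pinsky and L.~Silberman, An upper bound for the volumes of complements of periodic geodesics, Int. Math. Res. Not. (2019).

\bibitem{BEG} M.~Bj\"orklund, M.~Einsiedler and A.~Gorodnik, Quantitative multiple mixing, J. Eur. Math. Soc., 22 (2020).

\bibitem{BrPS} A.~Brandts, T.~Pinsky and L.~Silberman, Volumes of hyperbolic three-manifolds associated to modular links, Symmetry, 11 (2019).

\bibitem{BBB} M.~Bridgeman, J.~Brock and K.~Bromberg, Schwarzian derivatives, projective structures, and the Weil--Petersson gradient flow for renormalized volume, Duke Math. J., 168 (2019), 867--896.

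\bibitem{Brock} J.~Brock, Continuity of Thurston's length function, Geom. Funct. Anal., 10 (2000).

\bibitem{BB} J.~Brock and K.~Bromberg, Inflexibility, Weil--Petersson distance, and volumes of fibered 3-manifolds, Math. Res. Lett., 23 (2016).

\bibitem{BCM} J.~Brock, R.~Canary and Y.~Minsky, The classification of Kleinian surface groups, II, Ann. of Math., 176 (2012).

\bibitem{CM} D.~Chen and M.~M\"oller, Nonvarying sums of Lyapunov exponents of Abelian differentials in low genus, Geom. Topol., 16 (2012).

\bibitem{CS} Y.~Coud\`ene and B.~Schapira, Generic measures for hyperbolic flows on non-compact spaces, Israel J. Math., 179 (2010).

\bibitem{CKMV} T.~Cremaschi, Y.~Krifka, D.~Mart\'inez-Granado and F.~Vargas Pallete, Volume bound for the canonical lift complement of a random geodesic, Trans. Amer. Math. Soc. Ser. B, 10 (2023).

\bibitem{Dolgopyat} D.~Dolgopyat, Limit theorems for partially hyperbolic systems, Trans. Amer. Math. Soc., 356 (2004).

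\bibitem{Forni} G.~Forni, Deviation of ergodic averages for area-preserving flows on surfaces of higher genus, Ann. of Math., 155 (2002).

\bibitem{FH} P.~Foulon and B.~Hasselblatt, Contact Anosov flows on hyperbolic 3-manifolds, Geom. Topol., 17 (2013).

\bibitem{Fried} D.~Fried, Transitive Anosov flows and pseudo-Anosov maps, Topology, 22 (1983).

\bibitem{FKP} D.~Futer, E.~Kalfagianni and J.~Purcell, Dehn filling, volume, and the Jones polynomial, J. Differential Geom., 78 (2008).

\bibitem{GL} F.~Gardiner and N.~Lakic, Quasiconformal Teichm\"uller Theory, Amer. Math. Soc. (2000).

\bibitem{Gueritaud} F.~Gu\'eritaud, Veering triangulations and Cannon--Thurston maps, J. Topol., 9 (2016).

\bibitem{HRST} C.~Hodgson, J.~H.~Rubinstein, H.~Segerman and S.~Tillmann, Veering triangulations admit strict angle structures, Geom. Topol., 15 (2011).

\bibitem{KM} S.~Kojima and G.~McShane, Normalized entropy versus volume for pseudo-Anosovs, Geom. Topol., 22 (2018); arXiv:1411.6350.

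\bibitem{KS} K.~Krasnov and J.-M.~Schlenker, On the renormalized volume of hyperbolic 3-manifolds, Comm. Math. Phys., 279 (2008), 637--668.

\bibitem{LMT} M.~Landry, Y.~Minsky and S.~Taylor, Flows, growth rates, and the veering polynomial, Ergodic Theory Dynam. Systems, 43 (2023).

\bibitem{MT} Y.~Minsky and S.~Taylor, Fibered faces, veering triangulations, and the arc complex, Geom. Funct. Anal., 27 (2017).

\bibitem{RM} J.~A.~Rodr\'iguez-Migueles, A lower bound for the volumes of complements of periodic geodesics, J. London Math. Soc., 102 (2020).

\bibitem{Rudd} C.~G.~Rudd, Scalar curvature, volume, and Weil--Petersson translation length, arXiv:2610.21885.

\bibitem{Schlenker} J.-M.~Schlenker, The renormalized volume and the volume of the convex core of quasifuchsian manifolds, Math. Res. Lett., 20 (2013), 773--786, and its revised version.

\bibitem{Thurston} W.~Thurston, The geometry and topology of 3-manifolds, Lecture Notes, Princeton University (1979).

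\bibitem{Tsang} C.~C.~Tsang, Veering triangulations and pseudo-Anosov flows, Ph.D. thesis, University of California, Berkeley (2023).

\bibitem{Wolpert} S.~Wolpert, The hyperbolic metric and the geometry of the universal curve, J. Differential Geom., 31 (1990).

\end{thebibliography}
\end{document}
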